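# Breaking the square-root barrier for cliques in generalized Paley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega(p,d)$ be the largest size of a subset of $\mathbb F_p$ all of whose differences are $d$-th powers. For fixed $d$, the known upper bounds have order $\sqrt p$. We prove that $\omega(p,d)=o(\sqrt p)$ for all primes when $d$ is odd and larger than an absolute constant, and for almost all primes for every $d\ge4$. Both results follow from nontrivial bounds for $\sum_{a,b\in A}\chi(a-b)$ that hold for arbitrary sets of size $\varepsilon\sqrt p$.

## 1. Introduction

Let $\chi$ be a nontrivial multiplicative character of $\mathbb F_q$, with $\chi(0)=0$. For sets $A,B\subseteq\mathbb F_q$, a subgroup $G\le \mathbb F_q^*$ and $a\neq0$, the classical bounds are

$$\Big|\sum_{x\in A,\,y\in B}\chi(x+y)\Big|\le\sqrt{q|A||B|},\tag{1}$$

$$\Big|\sum_{\lambda\in G}\chi(a+\lambda)\Big|\le\sqrt q.\tag{2}$$

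Both are trivial for sets of size at most $\sqrt q$. Chang and Shparlinski [CS] note that (2) has resisted all attempts at improvement, and they pass this barrier by adding a second variable. It has also been passed for structured sets [Ch, SS], and for sums over three arbitrary sets [Ha].

For one arbitrary set, the basic test case is the clique problem. For $d\mid q-1$, let $\omega(q,d)$ be the largest size of a set $A\subseteq\mathbb F_q$ all of whose differences are $d$-th powers. When $-1$ is a $d$-th power, this is the clique number of the generalized Paley graph. The trivial bound is $\sqrt q$. Hanson and Petridis [HP] proved

$$\omega(p,d)\le\sqrt{p/d}+1$$

for primes $p$. Yip [Y1, Y2] treated prime powers, and Cochrane, Yip and Yoo [CYY] recently refined the quadratic case. To my knowledge, the bound $o(\sqrt p)$ was not known for any fixed $d$, even along a subsequence of primes.

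**Theorem 1.**

(a) *There is an absolute constant $d_0$ such that, if $d$ has an odd divisor at least $d_0$, then $\omega(p,d)=o(\sqrt p)$ as $p\to\infty$ through all primes $p\equiv1\pmod d$.*

(b) *For every $d\ge4$, we have $\omega(p,d)=o(\sqrt p)$ along a set of primes $p\equiv 1\pmod d$ of relative density one.*

We deduce this from two theorems on the inequality

$$\Big|\sum_{a,b\in A}\chi(a-b)\Big|\le(1-c)|A|^2\qquad\text{for all }A\subseteq\mathbb F_q\text{ with }|A|\ge\varepsilon\sqrt q.\tag{3}$$

Write $J(\alpha,\beta)=\sum_t\alpha(t)\beta(1-t)$ for the Jacobi sum.

**Theorem 2.** *For all $\varepsilon,\delta>0$ there are $c>0$ and $q_0$ such that (3) holds whenever $q\ge q_0$, the order of $\chi$ is at least $4$, and $|\operatorname{Im}J(\chi,\chi)|\ge\delta\sqrt q$.*

Some such hypothesis is needed in general fields, because $\chi$ may be trivial on a subfield of size $\sqrt q$. For a quartic character modulo $p=u^2+v^2$ with $v$ even, the hypothesis is $|v|\ge\delta\sqrt p$.

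**Theorem 3.** *There is an absolute constant $d_0$ with the following property. For every odd $d\ge d_0$ and every $\varepsilon>0$, there are $c>0$ and $q_0$ such that (3) holds for all primes $q\ge q_0$ and all $\chi$ of order $d$.*

For the shift $a=-1$, these theorems give a nontrivial bound below the range of (2).

**Corollary 4.** *Under the hypotheses of Theorem 2 or Theorem 3, with $c$ decreased if necessary, every subgroup $G\le\mathbb F_q^*$ with $|G|\ge\varepsilon\sqrt q$ satisfies*
$$\Big|\sum_{\lambda\in G}\chi(\lambda-1)\Big|\le(1-c)|G|.$$

The proofs use compactness and give no explicit rate. They do not cover $d=2,3$, or sums over two unrelated sets.

**Method.** We give each field element mass $q^{-1/2}$ and take a graph limit, in the sense of Lovász and Szegedy [LS], of the kernels $\chi^j(x-y)$. The limit satisfies a star–triangle relation of the kind familiar from spin models [Jo]. Unlike a character, the limit can have modulus strictly between $0$ and $1$. The relation turns this modulus into a spectral quantity, so a spectral projection isolates the pairs on which it equals $1$. In the presence of a clique, this forces identities between Jacobi sums (Section 4). It also forces a structure whose size does not depend on $\varepsilon$, which the polynomial method excludes in prime fields (Section 5).

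## 2. The limit kernels

Suppose that Theorem 2 or Theorem 3 fails. Then there are $q_n\to\infty$, characters $\chi_n$, and sets $A_n$ with $|A_n|\ge\varepsilon\sqrt{q_n}$, such that the mean of $\chi_n(a-b)$ over $A_n^2$ has modulus tending to $1$.

We may assume that $\chi_n(-1)=1$, since otherwise this mean vanishes. After dividing $A_n$ by a suitable difference $a-b$, the mean itself tends to $1$. By (1), $|A_n|\le(1+o(1))\sqrt{q_n}$.

We use the index set
$$I=\{\pm1,\pm2,\pm3\}\subset\mathbb Z\ \text{ for Theorem 2},\qquad I=(\mathbb Z/d\mathbb Z)\setminus\{0\}\ \text{ for Theorem 3}.$$
Thus $\chi_n^j$ is nontrivial for $j\in I$. Pass to a subsequence on which
$$c_{i,j}=\lim_{n\to\infty} J(\chi_n^i,\chi_n^j)/\sqrt{q_n}$$
exists whenever $i,j,i+j\in I$. Then $|c_{i,j}|=1$ and $c_{i,j}=c_{j,i}=\overline{c_{-i,-j}}$.

Below, superscripts on $W$ are labels rather than powers, and $W_x^j=W^j(x,\cdot)$.

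**Proposition 5.** *After passing to a further subsequence, there are a countably generated $\sigma$-finite measure space $(\Omega,\mu)$ and symmetric measurable kernels $W^j$, $j\in I$, with the following properties.*

**(P1)** *For each $(x,y)$ there is a probability measure $\pi$ on the unit circle with $W^j(x,y)=\int\zeta^j\,d\pi(\zeta)$ for all $j$. In the setting of Theorem 3, $\pi$ is supported on the $d$-th roots of unity.*

**(P2)** *The kernel $W^j$ defines a contraction $K_j$ on $L^2(\mu)$, and $K_j^*=K_{-j}$.*

**(P3)** *$\|W_x^j\|_4^4\le3$ for almost every $x$.*

**(P4)** *If $i,j,i+j\in I$, then for almost every $(x,y)$,*
$$K_{-i-j}(W_x^iW_y^j)=c_{i,j}\,W^{i+j}(x,y)\,W_x^{-j}W_y^{-i}.\tag{4}$$

**(P5)** *There is a set $A\subseteq \Omega$ of positive measure such that every $W^j$ equals $1$ almost everywhere on $A^2$.*

**(P6)** *Let $K_{n,j}$ be the matrix $\big(q_n^{-1/2}\chi_n^j(x-y)\big)_{x,y}$. Given $C\subseteq\Omega$ of finite measure and $\eta>0$, for all large $n$ there is $C_n\subseteq\mathbb F_{q_n}$ with $|C_n|\le(\mu(C)+\eta)\sqrt{q_n}$ and*
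$$\|1_{C_n}K_{n,j}1_{C_n}\|\ge\|1_CK_j1_C\|-\eta\qquad(j\in I).$$

*Proof.* Let $\mu_n$ be counting measure on $\mathbb F_{q_n}$ divided by $\sqrt{q_n}$. Then $K_{n,j}$ is the integral operator on $L^2(\mu_n)$ with kernel $\chi_n^j(x-y)$. It is a contraction, because its nonzero eigenvalues are normalized Gauss sums.

*Construction.* We build sets $\Omega_{n,1}\subseteq\Omega_{n,2}\subseteq\cdots$, starting from $\Omega_{n,1}=A_n$. Each is partitioned into cells. Both $\mu_n(\Omega_{n,k})$ and the number of cells will be bounded in terms of $k$ and $|I|$.

Suppose that $\mu_n(\Omega_{n,k})\le M_k$, where $M_k\ge1$. Start from the preceding partition, together with the cell $\Omega_{n,k}\setminus\Omega_{n,k-1}$. By the weak regularity lemma [FK], it has a refinement of bounded size such that, for every $j\in I$, the difference $\Delta$ between $\chi_n^j(x-y)$ and its averages on pairs of cells satisfies
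$$\Big|\iint_{\Omega_{n,k}^2}\Delta(x,y)f(x)g(y)\,d\mu_n\,d\mu_n\Big|\le\frac1{kM_k^2}\qquad\text{whenever }|f|,|g|\le1.$$
Obtain $\Omega_{n,k+1}$ by adding every point at which $|K_{n,j}1_C|>1/k$ for some $j$ and some union $C$ of these cells. Its measure is bounded by Chebyshev's inequality.

Pass to a diagonal subsequence on which, at each level, the inclusions between cells stabilize, the measures of cells converge, and the integrals of the kernels over pairs of cells converge. Represent the cells by correspondingly nested intervals of the limiting lengths. Let $\Omega$ be their union, with Lebesgue measure on the $\sigma$-algebra they generate.

On the square of each level, the limiting averaged kernels form bounded martingales. Let $W^j$ be their almost everywhere limits. After modification on a null set, (P1) holds by convexity. Properties (P2) and (P5) pass to the limit directly. For (P6), approximate $C$ by a finite union of cells and test the operators on step functions.

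We also have a counting statement. Take a simple graph on at most four vertices, put one of the kernels on each edge, and let each vertex range over a fixed finite union of cells. Then the integral of the product of the edge kernels converges to the corresponding integral on $\Omega$. Indeed, replacing the kernels one at a time by their level-$k$ averages costs $O(1/k)$. We then let $n\to\infty$ and $k\to\infty$.

*Proof of (P3).* If one of $x_1,\dots,x_4$ differs from the other three, Weil's bound [IK, Theorem 11.23] gives
$$\Big|\sum_t\chi_n^j\big((x_1-t)(x_2-t)\big)\,\chi_n^{-j}\big((x_3-t)(x_4-t)\big)\Big|\le3\sqrt{q_n}.$$
A cell $C$ contains at most $3|C|^2$ other quadruples. Hence $\|K_{n,j}1_C\|_4^4\le3\mu_n(C)^4+o(1)$. Jensen's inequality and Fatou's lemma give $\|K_j1_C\|_4^4\le3\mu(C)^4$. Let $C$ run through the cells containing $x$. Martingale convergence and Fatou's lemma then give (P3).

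It follows by approximation that $K_jf(x)=\int W_x^jf$ almost everywhere, for every $f\in L^2\cap L^{4/3}$.

*Proof of (P4).* Let $\alpha,\beta,\alpha\beta$ be nontrivial even characters. Unless $x=y=z$, we have
$$\sum_t\alpha(x-t)\,\beta(y-t)\,\overline{\alpha\beta}(z-t)=J(\alpha,\beta)\,(\alpha\beta)(x-y)\,\bar\beta(x-z)\,\bar\alpha(y-z)-1.\tag{5}$$
For distinct $x,y,z$, this follows from the substitution
$$u=\frac{(x-t)(z-y)}{(z-t)(x-y)},\qquad 1-u=\frac{(y-t)(x-z)}{(z-t)(x-y)}.$$
The term $-1$ accounts for $t=\infty$. If exactly two of the points coincide, both sides equal $-1$.

Let $f,g,h$ be indicators of cells. Take $\alpha=\chi_n^i$ and $\beta=\chi_n^j$, multiply (5) by $q_n^{-2}f(x)g(y)h(z)$, and sum. The term $-1$ and the triples $x=y=z$ contribute $o(1)$. The right side converges by the counting statement for a triangle. The left side is
$$\int(K_{n,i}f)(K_{n,j}g)(K_{n,-i-j}h)\,d\mu_n .$$
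For large $k$, the part outside $\Omega_{n,k+1}$ is at most $\|f\|_\infty\|g\|_2\|h\|_2/k$, by construction and Cauchy–Schwarz. The part inside converges by the counting statement for a star. Therefore
$$\int(K_if)(K_jg)(K_{-i-j}h)=c_{i,j}\iiint f(x)g(y)h(z)\,W^{i+j}(x,y)W^{-j}(x,z)W^{-i}(y,z).$$
By (P3), the functions $W_x^iW_y^j$ are bounded in $L^2$. So the left side equals $\iint f(x)g(y)\int h\,K_{-i-j}(W_x^iW_y^j)$. The cells form a countable generating family, and (4) follows. ∎

We shall use one consequence of (P1) repeatedly:

> If $|W^m(x,y)|=1$, then $W^{m+s}(x,y)=W^m(x,y)\,W^s(x,y)$.

Put $E_m(x)=\{y:|W^m(x,y)|=1\}$. Its measure is at most $3$ wherever (P3) holds.

## 3. Operator identities

Call a pair $(x,y)$ *regular* if (P3) holds at both points and (4) holds for all admissible $i,j$. Call $x$ *good* if $(x,y)$ is regular for almost every $y$, and each ball
$$\{y:\max_j\|W_y^j-W_x^j\|_4<\eta\},\qquad\eta>0,$$
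has positive measure. Since $L^4$ is separable, almost every point is good.

Let $x$ be good. By compactness, some vector $w=(w_j)$ lies in the essential range of $y\mapsto(W^j(x,y))_j$ on every one of these balls. We call $w$ a *diagonal value* at $x$. The notation $y\to x$ refers to a sequence along which, for all $j$,
$$W_y^j\to W_x^j\ \text{ in $L^4$ and almost everywhere},\qquad W^j(x,y)\to w_j .$$
Such a sequence can be chosen to avoid any given null set. Passing to the limit shows that **(4) also holds for $y=x$, with $w_{i+j}$ in place of $W^{i+j}(x,y)$.**

Call a good point a *loop* if it has a diagonal value with $|w_1|=1$. Then $|w_j|=1$ for all $j$. By (P5) and separability, almost every $a\in A$ is a loop with diagonal value $(1,\dots,1)$.

Fix a good point $x$, and let $D_j$ denote multiplication by $W_x^j$. Integrating (4) against step functions of $y$ gives an identity of bounded operators:
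$$K_{-i-j}D_iK_j=c_{i,j}\,D_{-j}K_{-i}D_{i+j}.\tag{6}$$
Put $m=i+j$ and $T_m=K_mK_{-m}$. Applying (6) twice gives
$$T_mD_iK_j=c_{i,j}K_mD_{-j}K_{-i}D_m=D_iK_jD_{-m}D_m.\tag{7}$$

The operator $T_m$ is a positive contraction. Its powers therefore converge strongly to the orthogonal projection $P_m$ onto its fixed space. **This projection does not depend on $x$.** Since $D_{-m}D_m$ is multiplication by $|W_x^m|^2$, iterating (7) gives
$$P_mD_iK_j=D_iK_j1_{E_m(x)}.\tag{8}$$

Finally, let $(y,z)$ be regular, and suppose that $i,j,l,j+l$ and $m=i+j+l$ lie in $I$. Apply (8), with $j+l$ in place of $j$, to the function $W_y^{-l}W_z^{-j}$. Using (4), we obtain the key identity
$$W^{-j-l}(y,z)\;P_m\big(W_x^iW_y^jW_z^l\big)=c_{j,l}\,W_x^i\,K_{j+l}\big(1_{E_m(x)}W_y^{-l}W_z^{-j}\big).\tag{9}$$
It also holds when $y=z$ is good, with a diagonal value on the left. We shall compare the expressions obtained by singling out different factors of the same triple product.

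## 4. Proof of Theorem 2

Choose a loop $a\in A$ with diagonal value $(1,\dots,1)$, such that every $\phi_j=W_a^j$ equals $1$ almost everywhere on $A$.

Let $(m,r)$ be $(1,2)$ or $(2,1)$, let $s=\pm r$, and put $E=E_m(a)$. Identity (9), with $x=y=z=a$ and $(i,j,l)=(-s,m,s)$, reads
$$P_m\big(\phi_m|\phi_r|^2\big)=c_{m,s}\,\phi_{-s}\,K_{m+s}\big(1_E\,\phi_{-s}\phi_{-m}\big).$$
The left side does not depend on the sign of $s$. Evaluate the right side at $y$ and let $y\to a$. Since $\mu(E)<\infty$, the limit is
$$c_{m,s}\int_E\phi_{m+s}\phi_{-s}\phi_{-m}=c_{m,s}\int_E|\phi_r|^2 .$$
The last integral is at least $\mu(A)>0$. Hence $c_{m,r}=c_{m,-r}$. The two choices of $(m,r)$ give
$$c_{1,-2}=c_{1,2}=c_{2,1}=c_{2,-1}=\overline{c_{1,-2}} .$$
For even $\chi$ we have $J(\chi,\chi^{-2})=J(\chi,\chi)$. Thus $\operatorname{Im}J(\chi_n,\chi_n)=o(\sqrt{q_n})$, contrary to hypothesis. ∎

## 5. Proof of Theorem 3

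Now let $d\ge5$ be odd. By (P1), the sets $E_1(x)$, $E_2(x)$ and $E_4(x)$ coincide. Call this set $E(x)$.

### 5.1. Neighbours of loops are loops

Put $\mathcal R=\overline{K_1L^2}=(\ker T_1)^\perp$. For good $x$, let $\mathcal R_x(j,r)$ be the closure of $K_jD_rL^2$. Equivalently, it is the closure of the set of $K_jf$ with $f\in L^2$ supported where $W_x^r\ne0$. In particular it is unchanged when $r$ is replaced by $-r$. By (6),
$$W_x^{r-j}\,\mathcal R_x(j,r)\subseteq\mathcal R_x(r,j).\tag{10}$$

Put $\mathcal R_x=\mathcal R_x(1,2)\subseteq\mathcal R$. Applying (10) twice, with $r=2$ or $r=-2$, shows that $\mathcal R_x$ is invariant under multiplication by $|W_x^1|^2$ and by $|W_x^3|^2$. It is therefore invariant under all bounded Borel functions of these two functions.

**Lemma 6.** *Let $x$ be good, and put $Z_x=\{0<|W_x^1|\le2|W_x^3|\}$. For every $g\in\mathcal R$ there is a measurable function $u$ such that*
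$$W_x^1u=P_2(W_x^1g),\qquad W_x^3u=P_4(W_x^3g),\qquad 1_{Z_x}W_x^1u\in\operatorname{ran}P_2 .$$

*Proof.* Put $\rho=|W_x^1|^2+|W_x^3|^2$ and work in $L^2(\rho\,d\mu)$. Let $\mathcal Y$ and $\mathcal Y'$ be the closures there of $K_1L^2(E(x))$ and $K_1L^2(\Omega\setminus E(x))$. By (8),
$$W_x^i\,\mathcal Y\subseteq\operatorname{ran}P_{i+1},\qquad W_x^i\,\mathcal Y'\subseteq\ker P_{i+1}\qquad(i=1,3).$$
Hence $\mathcal Y\perp\mathcal Y'$ and $\mathcal R\subseteq\mathcal Y\oplus\mathcal Y'$. Let $u$ be the $\mathcal Y$-component of $g$. The first two identities follow.

Put $\sigma=|W_x^1|^2/\rho$, with $\sigma=0$ where $\rho=0$. Since $K_1L^2(E(x))\subseteq\mathcal R_x$, we have $\sigma\mathcal Y\subseteq\mathcal Y\oplus\mathcal Y'$. For $v\in\mathcal Y$ and $v'\in\mathcal Y'$,
$$\int\sigma v\,\overline{v'}\,\rho\,d\mu=\langle W_x^1v,W_x^1v'\rangle=0 .$$
So $\sigma\mathcal Y\subseteq\mathcal Y$. Since $Z_x=\{0<\sigma\le4/5\}$, it follows that $1_{Z_x}u\in\mathcal Y$. This gives the third assertion. ∎

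**Lemma 7.** *Let $a$ be a loop and put $\phi_j=W_a^j$. Then almost every $z$ with $(\phi_1\phi_2\phi_3)(z)\ne0$ is a loop.*

*Proof.* We may assume that $z$ is good and $(a,z)$ is regular. Put $\psi_j=W_z^j$ and
$$h=\phi_3\phi_{-1},\qquad g=\phi_3\phi_{-1}\psi_{-1},\qquad g'=\psi_3\phi_{-1}\psi_{-1}.$$
Since $a$ is a loop, applying (4) twice at $(a,a)$ gives $T_2h=h$.

*Step 1: $g$ and $g'$ lie in $\mathcal R_z$.* As $\phi_2(z)\ne0$, identity (4) shows that $\phi_{-1}\psi_{-1}$ is a multiple of $K_{-2}(\phi_1\psi_1)$. It therefore lies in both $\mathcal R_a(-2,1)$ and $\mathcal R_z(-2,1)$. By (10), $g\in\mathcal R_a\subseteq\mathcal R$ and $g'\in\mathcal R_z$.

Now write $h=K_2f$, so that
$$g=\psi_{-1}K_2(1_{\psi_1\ne0}f)+\psi_{-1}K_2(1_{\psi_1=0}f).$$
The first term lies in $\mathcal R_z$ by (10). The second lies in $\ker T_1=\mathcal R^\perp$ by (7). Since $g\in\mathcal R$, the second term vanishes. Thus $g\in\mathcal R_z$.

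*Step 2: the function $h_1=1_{\psi_1\ne0}\,h$ is fixed by $P_2$.* Put $\theta_k=|\psi_1|^{-2}1_{|\psi_1|>1/k}$. By Step 1, $\theta_kg$ and $\theta_kg'$ lie in $\mathcal R$. Also $\psi_1\theta_kg\to h_1$ in $L^2$.

Hence $h_1$ belongs to $\mathcal V=\overline{\psi_1\mathcal R}$, while $h-h_1$ is orthogonal to $\mathcal V$. By (8), $P_2$ preserves $\mathcal V$, so it commutes with the projection onto $\mathcal V$. Therefore $P_2h_1=h_1$.

*Step 3: comparison at $a$ and $z$.* Apply Lemma 6 at $z$ to $\theta_kg$, obtaining $u_k$. Apply it at $a$ to $\theta_kg'$, obtaining $u_k'$. By Step 2, $\psi_1u_k\to h_1$ in $L^2$. Since $\psi_3g=\phi_3g'$, we have $\psi_3u_k=\phi_3u_k'$.

The functions $1_{Z_a}\phi_1u_k'$ lie in $\operatorname{ran}P_2$, and
$$\big\langle1_{Z_a}\phi_1u_k',\,\psi_3\psi_{-1}\big\rangle=\int_{Z_a}\frac{\phi_1}{\phi_3}\,|\psi_3|^2\,\psi_1u_k\ \longrightarrow\ \int_{Z_a}|\phi_1|^2|\psi_3|^2\,1_{\psi_1\ne0}.$$

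Let $N$ be the set of $z$ for which the last integral vanishes. By symmetry and Fubini, for almost every $y\in Z_a$ we have $W_y^1W_y^3=0$ almost everywhere on $N$. As $a$ is a loop, a sequence $y\to a$ eventually lies in $Z_a$. Hence $\phi_1\phi_3=0$ almost everywhere on $N$.

So $P_2(\psi_3\psi_{-1})\ne0$ for almost every $z$ under consideration. If $w$ is a diagonal value at $z$, then (4) gives $T_2(\psi_3\psi_{-1})=|w_2|^2\psi_3\psi_{-1}$. Thus $|w_2|=1$. Since $d$ is odd, $|w_1|=1$. ∎

### 5.2. A structure of absolute size

**Lemma 8.** *There are an absolute constant $\gamma>0$ and a set $C\subseteq\Omega$ with $\mu(C)\le435$ such that $\|1_CK_s1_C\|\ge\gamma$ for all $s\not\equiv0,1,2\pmod d$.*

*Proof.* Let $\kappa$ be the supremum of $\mu(E(x))$ over all loops $x$. Then $0<\kappa\le3$. Choose a loop $a$ such that $Y=E(a)$ has measure at least $\kappa/2$. Put
$$\phi_j=W_a^j,\qquad X_s=K_s(1_Y\phi_{-s}),\qquad X=|X_1|=|X_{-1}|.$$

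*Step 1: two identities.* Apply (9) to $P_1(\phi_2\,\phi_{1-s}\,\phi_{s-2})$, singling out first $\phi_2$ and then $\phi_{1-s}$. This gives
$$|\phi_2|\,X=|\phi_{1-s}X_s|\le|X_s|\qquad(s\ne0,1,2).\tag{11}$$

Next let $(i,j)$ be $(2,1)$ or $(-2,2)$, so that $m=i+j+1$ is $4$ or $1$. Apply (9) to $P_m(\phi_i\,W_z^j\,\phi_1)$, singling out first $\phi_i$ and then $W_z^j$. Evaluating at $y$, we find that for almost every $(y,z)$,
$$|\phi_i(y)|\,\Big|\int_YW_y^{j+1}W_z^{-1}\phi_{-j}\Big|=|\phi_{j+1}(z)\,W_y^j(z)|\,\Big|\int_{E(z)}W_y^{i+1}\phi_{-1}\phi_{-i}\Big| .$$
Let $y\to a$. For almost every $z$ we obtain
$$X(z)=|\phi_j(z)\phi_{j+1}(z)|\,\Big|\int_{E(z)}\phi_{i+1}\phi_{-1}\phi_{-i}\Big|.\tag{12}$$

*Step 2: upper bounds for $X$.* Put $\Theta=|\phi_1\phi_2\phi_3|$ and $S=\{\Theta\ne0\}$. The two cases of (12) show that $X$ vanishes outside $S$ and that
$$X\le|\phi_1\phi_2|\,e,\qquad\text{where }\ e(z)=1_S(z)\int_{E(z)}\Theta .$$
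By Lemma 7, $\mu(E(z))\le\kappa$ for almost every $z\in S$. Hence $e\le\kappa$. The relation $y\in E(z)$ is symmetric, so Schur's test gives $\|e\|_2\le\kappa\|\Theta\|_2\le\sqrt3\,\kappa$. Therefore
$$X\le\kappa|\phi_1\phi_2|,\qquad\|X\|_1\le3\kappa,\qquad\|X\|_2\le\sqrt3\,\kappa.\tag{13}$$

*Step 3: $X$ is comparable to $\kappa$ on a large set.* By (4), $K_{-1}(\phi_3\phi_{-2})$ is a unimodular multiple of $\phi_2\phi_{-3}$. Since $\phi_1\phi_2\phi_{-3}=1$ on $Y$,
$$\Big|\int X_{-1}\phi_3\phi_{-2}\Big|=\Big|\int_Y\phi_1\,K_{-1}(\phi_3\phi_{-2})\Big|=\mu(Y)\ge\kappa/2 .$$
Put $\theta=1/144$ and $B=\{X\ge\theta\kappa\}$. The complement of $B$ contributes at most $(\theta\kappa\|X\|_1)^{1/2}\sqrt3\le\kappa/4$ to the first integral. Together with (13), this gives
$$\tfrac14\le\mu(B)\le432,\qquad|\phi_1|,|\phi_2|\ge\theta\ \text{ on }B.\tag{14}$$

*Step 4: $\kappa$ is bounded below.* Put $v=|\phi_1|^2X_1$. By (14), $\|v\|_2^2\ge\theta^6\kappa^2/4$.

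Take the operators $D_j$ at $a$, and write $\doteq$ for equality up to a unimodular constant. By (6),
$$\phi_1X_1=D_1K_1D_{-2}(1_Y\phi_1)\doteq K_2D_{-1}X_{-1},$$
$$v\doteq D_{-1}K_2D_{-1}X_{-1}\doteq K_1D_{-2}K_1X_{-1}.$$
Taking the inner product with $v$ gives $\|v\|_2^2\le\|X\|_2\|K_{-1}v\|_2$.

Let $Q=D_1K_11_Y$. By (8), $Q=P_2D_1K_1$, so $K_{-1}v=Q^*Q(1_Y\phi_{-1})$. By (P3),
$$\|Qf\|_2\le\sqrt3\,\|1_Yf\|_1\le\sqrt{3\kappa}\,\|f\|_2 .$$
Thus $\|K_{-1}v\|_2\le3\kappa^{3/2}$. Combining these bounds gives $\theta^6\kappa^2/4\le3\sqrt3\,\kappa^{5/2}$, so $\sqrt\kappa\ge\theta^6/21$.

Finally take $C=Y\cup B$. By (11) and (14), for $s\ne0,1,2$,
$$\|1_CK_s1_C\|\ge\frac{\|1_BX_s\|_2}{\sqrt{\mu(Y)}}\ge\frac{\theta^2\sqrt\kappa}2\ge\frac{\theta^8}{42}.\qquad∎$$

### 5.3. Prime fields exclude this structure

The next lemma is the only place where primality is used. Its proof is a determinant form of the Hanson–Petridis argument that tolerates exceptional pairs. Estimate (15) also follows from Lewko's incidence theorem [Le].

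**Lemma 9.** *Let $\chi$ have order $d$ modulo a prime $p$ that is sufficiently large in terms of $d$. Let $C\subseteq\mathbb F_p$ satisfy $|C|\le500\sqrt p$, and put $M_s=\big(p^{-1/2}\chi^s(x-y)\big)_{x,y\in C}$. Then*
$$\sum_{s=1}^{d-1}\|M_s\|^4\ll d^{2/3},$$
*with an absolute implied constant.*

*Proof.* Let $H=\ker\chi$ and $D=|H|=(p-1)/d$. We first show that if $U\subseteq\mathbb F_p$ and $V\subseteq\mathbb F_p^*$ have size at most $500\sqrt p$, then
$$\#\{(u,v)\in U\times V:\ 1-u/v\in H\}\ll p\,d^{-1/3}.\tag{15}$$

Put $L=\lceil d^{1/3}\rceil$ and $r=\lceil500\sqrt p/L\rceil$, so that $r\le D$ for large $p$. Enlarge $U$ to have $Lr$ elements. The $Lr$ exponents $e=lD+i$, with $0\le l<L$ and $0\le i<r$, are distinct and less than $p$. Consider
$$\Delta(t)=\det\big((t-u)^e\big)_{u,e}\in\mathbb F_p[t].$$
Its degree is at most $L^2rD$. By the binomial theorem and Cauchy–Binet, its top coefficient is
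$$\det\big((-u)^k\big)_{u,\;0\le k<Lr}\cdot\det\Big(\binom ek\Big)_{0\le k<Lr,\;e}.$$
Both factors are nonzero modulo $p$, by Vandermonde's formula. So $\Delta\ne0$.

Fix $v\in V$, and consider the $n_v$ rows with $1-u/v\in H$. In these rows $(v-u)^D=v^D$. So the coefficient of $(t-v)^k$ in $(t-u)^e$ is $\binom ek v^{lD}(v-u)^{i-k}$.

A combination of these rows is therefore divisible by $(t-v)^k$ if it annihilates the $r+k-1$ functions $u\mapsto(v-u)^j$ with $-k<j<r$. We can choose linearly independent such combinations for $k=1,\dots,n_v-r$. Hence $\Delta$ vanishes at $v$ to order at least $\frac12\max(n_v-r,0)^2$. Comparing with the degree and applying Cauchy–Schwarz,
$$\sum_{v\in V}n_v\le r|V|+(2L^2rD|V|)^{1/2}\ll p\,d^{-1/3}.$$
This proves (15).

Now use $\|M_s\|^4\le\operatorname{tr}\big((M_sM_s^*)^2\big)$ and add the nonnegative term for the trivial character. By orthogonality, the sum in the lemma is at most $dp^{-2}$ times the number of $(y,y',z,z')\in C^4$ with
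$$\frac{(z-y)(z'-y')}{(z-y')(z'-y)}\in H .$$
Fix $y'\ne z'$ and put $\tau(t)=(t-y')/(t-z')$. For $z\ne z'$, the displayed ratio equals $1-\tau(y)/\tau(z)$. By (15), the number of quadruples is $\ll|C|^2(p\,d^{-1/3}+|C|)$. The lemma follows. ∎

Lemma 8, property (P6) and Lemma 9 together give $(d-3)\gamma^4\ll d^{2/3}$, with absolute constants. This is false once $d$ exceeds an absolute constant $d_0$. Theorem 3 follows. ∎

## 6. Proofs of Theorem 1 and Corollary 4

If all differences of $A$ are $d$-th powers and the order of $\chi$ divides $d$, then $\sum_{a,b\in A}\chi(a-b)=|A|^2-|A|$. So Theorem 1(a) follows at once from Theorem 3.

For Theorem 1(b), fix $d\ge4$. For a prime ideal $\mathfrak p\nmid d$ of $\mathbb Q(\zeta_d)$, let $\chi_{\mathfrak p}$ be the $d$-th power residue character. By Weil [We],
$$\Lambda(\mathfrak p)=J(\chi_{\mathfrak p},\chi_{\mathfrak p})^2/N\mathfrak p$$
defines an algebraic Hecke character of absolute value one.

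This character has infinite order. Indeed, if $N\mathfrak p=p\equiv1\pmod d$ and $\Lambda(\mathfrak p)$ were a root of unity, then the ideal $(p)$ would be a square, although $p$ is unramified. By Hecke's equidistribution theorem [La, Chapter XV], the values $\Lambda(\mathfrak p)$ are therefore equidistributed on the unit circle.

Almost all prime ideals have degree one, and exactly $\varphi(d)$ of them lie above each $p\equiv1\pmod d$. Hence the primes $p\equiv1\pmod d$ for which every character of order $d$ satisfies $|\operatorname{Im}J(\chi,\chi)|<\delta\sqrt p$ have upper relative density $O(\delta)$.

Apply Theorem 2 and let $\delta\to0$. For each $\varepsilon>0$, the primes with $\omega(p,d)\ge\varepsilon\sqrt p$ have density zero. Diagonalizing over $\varepsilon$ proves Theorem 1(b). ∎

For Corollary 4, put $S=\sum_{\lambda\in G}\chi(\lambda-1)$. If $\chi$ is trivial on $G$, then $\sum_{a,b\in G}\chi(a-b)=|G|\,S$, and (3) applies. Otherwise, the substitution $\lambda\mapsto\lambda^{-1}$ gives
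$$2S=\sum_{\lambda\in G}\chi(\lambda-1)\big(1+\chi(-1)\bar\chi(\lambda)\big),$$
and Cauchy–Schwarz yields $|S|\le|G|/\sqrt2$. ∎
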